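\documentclass[12pt]{amsart}

\usepackage{amssymb, amsthm, hyperref, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}

\def\R{\mathbb R}
\def\W{\mathcal W}
\def\Sh{\operatorname{Sh}}
\def\Cen{\operatorname{Cen}}
\def\rep{\operatorname{rep}}
\def\asdim{\operatorname{asdim}}
\def\e{\varepsilon}

\begin{document}

\title[Stable cylinders and quasi-trees]
{Globally stable cylinders and products of quasi-trees for all hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every hyperbolic group has globally stable cylinders. This answers a question raised by Rips and Sela in their work on equations over hyperbolic groups. We also prove that a hyperbolic group with $n$-dimensional boundary acts on a product of $n+1$ quasi-trees with quasi-isometrically embedded orbits, and this number of factors is optimal. As an application, all systems of equations over a torsion-free hyperbolic group can be lifted to a free group by one fixed choice of representatives.
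\end{abstract}

\maketitle

\section{Introduction}

The standard way to solve equations over a hyperbolic group is to lift them to a free group, where Makanin's algorithm \cite{Mak} is available. The lifting was invented by Rips and Sela \cite{RS}. They replace group elements by \emph{canonical representatives}, which are paths chosen so that the triangles coming from the equations are tripods apart from a few small loops. Dahmani \cite{Dah} extended the method to inequations, and Dahmani and Guirardel \cite{DG} to groups with torsion. Groves and Wilton \cite{GW} build on Dahmani's work to decide whether a system has finitely many solutions, or finitely many conjugacy classes of solutions.

In spite of their name, these representatives depend on the solution being lifted, and their quality depends on the size of the system. Rips and Sela asked whether a single choice can serve for the whole group \cite[p.~508]{RS}, and Mineyev returned to the question in \cite[p.~808]{Min}. It is usually stated in terms of the thickened geodesics from which the representatives are extracted. We write $(y|z)_x$ for the Gromov product.

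\begin{definition}\label{d:cyl}
A \emph{system of cylinders} on a Cayley graph of $\Gamma$ assigns a set of vertices $C(x,y)$ to each pair $x,y\in\Gamma$, so that $C(x,y)=C(y,x)$ and $C(gx,gy)=gC(x,y)$, and so that, for some constant $\kappa$, every geodesic $\gamma$ from $x$ to $y$ satisfies $\gamma\subseteq C(x,y)\subseteq N_\kappa(\gamma)$.

The system is \emph{globally $k$-stable} if there is $r$ such that, for all $x,y,z\in\Gamma$, the sets $C(x,y)$ and $C(x,z)$ agree inside the ball $B(x,(y|z)_x)$ once $k$ suitable balls of radius $r$ have been removed.
\end{definition}

\begin{thmA}\label{t:A}
Let $\Gamma$ be an infinite hyperbolic group and let $n=\dim\partial\Gamma$. Every Cayley graph of $\Gamma$ with respect to a finite generating set has a globally $(n+1)$-stable system of cylinders.
\end{thmA}

Globally stable cylinders were constructed for $C'(1/8)$ groups in \cite{RS}, for cubulated hyperbolic groups by Lazarovich and Sageev \cite{LS}, and for residually finite hyperbolic groups by Petyt, Spriano and Zalloum \cite{PSZ}. The last hypothesis is a real restriction, since a torsion-free hyperbolic group that is not residually finite has recently been constructed \cite{OAI}.

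Residual finiteness enters \cite{PSZ} through a theorem of Bestvina, Bromberg and Fujiwara \cite{BBF}: a residually finite hyperbolic group has property (QT), meaning that it acts on a finite product of quasi-trees with quasi-isometrically embedded orbits. (A \emph{quasi-tree} is a connected graph quasi-isometric to a tree.) Our next result removes the hypothesis and determines how many factors are needed.

\begin{thmA}\label{t:B}
Let $\Gamma$ be an infinite hyperbolic group and let $n=\dim\partial\Gamma$. Then $\Gamma$ acts on quasi-trees $Y_0,\ldots,Y_n$ so that the orbit map $\Gamma\to Y_0\times\cdots\times Y_n$ of the diagonal action is a quasi-isometric embedding. This map coarsely preserves medians. No product of $n$ quasi-trees admits a quasi-isometric embedding of $\Gamma$.
\end{thmA}

The existence of an equivariant embedding that coarsely preserves medians answers a question from \cite{PSZ}. The number of factors appears to be new even for residually finite groups. In \cite{BBF} the quasi-trees are acted on by a subgroup of large finite index, and their number grows with that index.

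Theorem \ref{t:B} is an equivariant counterpart of the theorem of Buyalo, Dranishnikov and Schroeder \cite{BDS} that $\Gamma$ embeds quasi-isometrically in a product of $n+1$ binary trees. One cannot ask for equivariance and for genuine trees at the same time, because $\Gamma$ may have property (T).

For equations, Theorem \ref{t:A} has the following consequence.

\begin{thmA}\label{t:C}
Let $\langle\mathcal A\mid\mathcal R\rangle$ be a finite presentation of a torsion-free hyperbolic group $\Gamma$. There are a constant $K$ and a set-theoretic section $\rep\colon\Gamma\to F(\mathcal A)$, with $\rep(g^{-1})=\rep(g)^{-1}$ and $|\rep(g)|\le K|g|+K$, such that for all $g,h\in\Gamma$ the element
\[
\rep(g)\rep(h)\rep(gh)^{-1}
\]
is a product of at most $K$ conjugates of elements of $\mathcal R^{\pm1}$.
\end{thmA}

Thus $\Gamma$ has an equivariant bicombing whose triangles have uniformly bounded area. Mineyev \cite{Min} obtained such a statement with rational $1$-chains in place of paths.

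\begin{remark}
The starting point of the proofs is that a finite-index subgroup is not needed in order to make a collection of segments sparse. Seen from any base point, the translates of a \emph{single} long segment are already so sparse that their shadows cannot form long chains (Proposition \ref{p:orbit}).

Several of the other ingredients adapt older ideas. Enlarging a set by the smaller sets that it meets is familiar from Buyalo's embeddings into products of trees \cite{Buy} and from the forcing sequences of \cite{BBFS}. The selection of centres in Section \ref{s:Count} is modelled on Krieger's marker lemma \cite{Kri}. The passage from cylinders to paths in Section \ref{s:Eq} is due to Rips and Sela.
\end{remark}

The paper is organized as follows. Section \ref{s:Hyp} fixes notation. In Section \ref{s:Thin} we introduce \emph{thin families} of segments and show that they exist. A thin family gives a quasi-tree (Section \ref{s:Trees}), and a list of thin families gives stable cylinders (Section \ref{s:Cyl}). At that point Theorems \ref{t:A} and \ref{t:B} are proved with some larger number in place of $n+1$. Section \ref{s:Count} reduces the number to $n+1$. In Section \ref{s:Eq} we prove Theorem \ref{t:C} and pose some questions.

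\section{Hyperbolic geometry}\label{s:Hyp}

From now on $\Gamma$ is an infinite hyperbolic group and $X$ is its Cayley graph for a fixed finite generating set; see \cite[Part III]{BH} for background. All points are vertices. The Gromov product
\[
(y|z)_x=\tfrac12\big(d(x,y)+d(x,z)-d(y,z)\big)
\]
is $1$-Lipschitz in each argument, and $(x|y)_p+(x|p)_y=d(p,y)$. Fix an integer $\delta\geq1$ for which the following standard properties hold.
\begin{enumerate}[(H1)]
\item $(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\delta$.
\item If $t\le(y|z)_x$, the points at distance $t$ from $x$ on any geodesics $[x,y]$ and $[x,z]$ are within $\delta$ of each other.
\item $(x|y)_p\le d(p,[x,y])\le(x|y)_p+\delta$.
\item Each side of a geodesic quadrilateral lies within $2\delta$ of the union of the other three. Bi-infinite geodesics with the same endpoints lie within $2\delta$ of each other.
\item Every vertex lies within $\delta$ of a geodesic ray issuing from $1$.
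\end{enumerate}
The symbol $O(\delta)$ stands for a quantity bounded by an absolute multiple of $\delta$.

We say that $(x,y)$ \emph{$r$-crosses} $(p,q)$ if $(x|q)_p\le r$ and $(p|y)_q\le r$. A geodesic $\sigma$ has initial point $\sigma^-$ and terminal point $\sigma^+$, and $(x,y)$ \emph{follows} $\sigma$ if it $\delta$-crosses $(\sigma^-,\sigma^+)$.

\begin{lemma}\label{l:cross}
\leavevmode
\begin{enumerate}
\item If $(x,y)$ $r$-crosses $(p,q)$ and $d(p,q)>4r+4\delta$, then every geodesic from $x$ to $y$ passes within $r+2\delta$ of $p$, and later within $r+2\delta$ of $q$.
\item If $p',q'$ lie in this order on a geodesic from $p$ to $q$, then $(x|q')_{p'}\le(x|q)_p$. If moreover $d(p,p')>(x|q)_p+\delta$, then $(x|q')_{p'}\le\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $(y|q)_p\geq d(p,q)-r>r+\delta$, so $(x|y)_p\le r+\delta$ by (H1). The same holds at $q$. Now use (H3). The order is as stated because $d(x,q)-d(x,p)\ge d(p,q)-2r>2r+4\delta$.

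(2) The first assertion is the triangle inequality. For the second, $(p|x)_{p'}\ge d(p,p')-(x|q)_p>\delta$ and $(p|q')_{p'}=0$, so (H1) applies.
\end{proof}

We also need the inequality behind the construction of visual metrics. Put $\e=(\log2)/2\delta$.

\begin{lemma}\label{l:sum}
For any points $x,u_0,\ldots,u_h$ with $h\ge1$,
\[
e^{-\e(u_0|u_h)_x}\le 2\sum_{l=0}^{h-1}e^{-\e(u_l|u_{l+1})_x}.
\]
\end{lemma}
\begin{proof}
Let $S$ be the sum. Choose a step $(u_l,u_{l+1})$ such that the steps before it contribute at most $S/2$, and so do the steps after it. By induction, $e^{-\e(\cdot|\cdot)_x}$ is at most $S$ on each of the pairs $(u_0,u_l)$, $(u_l,u_{l+1})$, $(u_{l+1},u_h)$ that spans at least one step. Two applications of (H1) give the bound $e^{2\e\delta}S=2S$.
\end{proof}

For $A>0$, the \emph{$A$-components} of a metric space are the classes of the equivalence relation generated by $d(u,v)\le A$.

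\section{Thin families}\label{s:Thin}

Put $\theta=100\delta$.

\begin{definition}
A \emph{marker} is an ordered pair $w=(p,q)$ with $d(p,q)\ge10\theta$. It has \emph{back} $p$, \emph{front} $q$, \emph{length} $d(p,q)$ and \emph{reverse} $\bar w=(q,p)$. It \emph{lies on} a geodesic if both of its ends do.

A \emph{family} is a $\Gamma$-invariant set of markers of bounded length that is closed under reversal. A finite list of families is \emph{$\ell$-dense} if every geodesic of length $\ell$ has a marker from one of the families lying on it. It is \emph{dense} if this holds for some $\ell$.
\end{definition}

Fix a base point $x$. The \emph{depth} of a point $q$ is $|q|=d(x,q)$, and its \emph{shadow} is
\[
\Sh_x(q)=\{y\mid (x|y)_q\le\theta\}=\{y\mid(q|y)_x\ge|q|-\theta\}.
\]
A \emph{chain} is a sequence $q_0,\ldots,q_k$ in which consecutive terms have intersecting shadows. By (H1), a chain satisfies
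\begin{equation}\label{e:link}
(q_i|q_{i+1})_x\ge\min\{|q_i|,|q_{i+1}|\}-\theta-\delta .
\end{equation}
A marker $(p,q)$ is \emph{seen from} $x$ if $(x|q)_p\le\theta$. For a family $\W$, let $Z_x(\W)$ be the set of fronts of the markers in $\W$ that are seen from $x$.

\begin{definition}
A set $Z$ is \emph{$\Lambda$-thin from $x$} if every chain $q_0,\ldots,q_k$ in $Z$ satisfies $(q_0|q_k)_x\ge\min_i|q_i|-\Lambda$. A family $\W$ is \emph{thin} if, for some $\Lambda$, the set $Z_x(\W)$ is $\Lambda$-thin from $x$.
\end{definition}

By invariance, neither this property nor the constant $\Lambda$ depends on $x$. If shadows are pictured as balls in $\partial\Gamma$, thinness says that a chain of balls is never much wider than its largest member. It can be checked locally.

\begin{lemma}\label{l:local}
Given $N$, $D$ and $\beta\geq10\theta$, there are $R$ and $\Lambda$ with the following property. A set $Z$ is $\Lambda$-thin from $x$ provided that, for each $q\in Z$, one of the following holds:
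\begin{enumerate}[(i)]
\item $Z\cap B(q,R)$ has at most $N$ points of any given depth; or
\item every point of $Z\cap B(q,R)$ has depth within $\beta$ of $|q|$, and the $3\beta$-components of $Z\cap B(q,R)$ have diameter at most $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
All Gromov products are based at $x$. Define $\Lambda_1$ by
\[
e^{\e\Lambda_1}=2e^{\e(\theta+3\delta)}\Big(\frac{2N}{1-e^{-\e}}+1\Big).
\]
Put $\Lambda_0=\max\{\Lambda_1,D\}+\delta$ and $\Lambda=\Lambda_0+\delta$, and choose $R\ge4\Lambda$ with $NRe^{-\e(R/2-\Lambda)}\le1$.

We prove by induction on $k$ that if $q=q_0,\ldots,q_k$ is a chain in $Z$ whose first term has the least depth $t$, then $(q|q_k)\ge t-\Lambda_0$. Cutting an arbitrary chain at a term of least depth then gives the inequality in the definition of $\Lambda$-thinness. In the inductive step we may use that inequality for shorter chains.

By induction $(q|q_i)\ge t-\Lambda_0$ for $i<k$, and so $(q|q_k)\ge t-\Lambda$ by \eqref{e:link}. Let $q=u_0,\ldots,u_h$ be the terms of depth at most $t+R/2$, in order. Each is within $R/2+2\Lambda\le R$ of $q$. The terms between $u_l$ and $u_{l+1}$, if there are any, form a shorter chain of depth greater than $t+R/2$. Hence
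\begin{equation}\label{e:steps}
(u_l|u_{l+1})\ge\min\{|u_l|,\,|u_{l+1}|,\,t+R/2-\Lambda\}-\theta-3\delta .
\end{equation}
In the same way $(u_h|q_k)\ge t-\theta-2\delta$. By (H1) it is now enough to show that $(q|u_h)\ge t-\max\{\Lambda_1,D\}$.

Suppose that (i) holds at $q$. After cutting out loops we may assume that the $u_l$ are distinct, that \eqref{e:steps} still holds, and that $h\geq1$. There are then at most $N$ terms of each depth, and $h\le NR$. Lemma \ref{l:sum} gives
\[
e^{-\e(q|u_h)}\le2e^{\e(\theta+3\delta)}\Big(\frac{2N}{1-e^{-\e}}+NRe^{-\e(R/2-\Lambda)}\Big)e^{-\e t}\le e^{-\e(t-\Lambda_1)} .
\]

Suppose that (ii) holds at $q$. Then \eqref{e:steps} gives $d(u_l,u_{l+1})\le2\beta+2\theta+6\delta\le3\beta$. So $d(q,u_h)\le D$, and $(q|u_h)\ge t-D$.
\end{proof}

Both conditions pass to subsets, so $R$ may be replaced by any larger number.

\begin{proposition}\label{p:orbit}
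If $w$ is a sufficiently long marker, then the family $\Gamma w\cup\Gamma\bar w$ is thin. In particular, for every sufficiently large $L$ there is an $L$-dense list of thin families in which every marker has length $L$.
\end{proposition}
\begin{proof}
Let $N=2|B(1,3\theta)|$, let $R$ be given by Lemma \ref{l:local} for this $N$ and any $D$ and $\beta$, and suppose that $w$ has length $L\ge R+10\theta$. We check (i) for $Z=Z_x(\Gamma w\cup\Gamma\bar w)$.

Fix $q\in Z$, a geodesic $[x,q]$ and a depth $s$. Let $(p',q')$ be a marker in the family that is seen from $x$, with $q'\in B(q,R)$ and $|q'|=s$. By (H3), $p'$ lies within $\theta+\delta$ of a point of $[x,q']$, and the depth of that point differs from $s-L$ by at most $\theta+\delta$. This depth is less than $s-R\le(q|q')_x$, so by (H2) the point is within $\delta$ of the point of $[x,q]$ of the same depth. Thus $p'$ lies in a ball of radius $3\theta$ that depends only on $[x,q]$ and $s$. Since $\Gamma$ acts freely on vertices, each vertex is the back of at most two markers of the family. So there are at most $N$ possibilities for $q'$.

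The markers of length $L$ fall into finitely many families of this kind, and these form the required list.
\end{proof}

\begin{lemma}\label{l:pad}
If there is a dense list of $m$ thin families, then there is one in which all markers have the same length.
\end{lemma}
\begin{proof}
Choose $L$ that exceeds all the lengths by at least $4\theta$. Replace each family $\W$ by the family of pairs $(\hat p,\hat q)$ at distance $L$ such that some $(p,q)\in\W$ lies, in this order, on a geodesic from $\hat p$ to $\hat q$, at distance at least $2\theta$ from both ends. The new list is dense.

Suppose that $(\hat p,\hat q)$ is seen from $x$. By Lemma \ref{l:cross}(2), $(p,q)$ is seen from $x$ and $(x|\hat q)_q\le\delta$. So $|\hat q|\ge|q|+\theta$ and $(q|\hat q)_x\ge|q|-\delta$, and (H1) gives $\Sh_x(\hat q)\subseteq\Sh_x(q)$. A chain of new fronts therefore gives a chain of old fronts, with corresponding terms at distance at most $L$. Thinness follows, with $\Lambda+3L$ in place of $\Lambda$.
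\end{proof}

\section{Quasi-trees}\label{s:Trees}

Say that a geodesic \emph{avoids} a family $\W$ if there is no marker in $\W$ both of whose ends lie within $2\delta$ of it. Let $Y(\W)$ be the graph with vertex set $\Gamma$ in which two distinct vertices are adjacent if some geodesic of $X$ between them avoids $\W$. The group $\Gamma$ acts on $Y(\W)$. Every edge of $X$ avoids $\W$, so the identity map $X\to Y(\W)$ is $1$-Lipschitz.

\begin{proposition}\label{p:tree}
Let $\W$ be thin and let $Y=Y(\W)$. There is $\Delta$ such that, for any geodesic $[x,y]$ of $X$ and any $v\in[x,y]$, every path in $Y$ from $x$ to $y$ passes within $Y$-distance $\Delta$ of $v$. Consequently $Y$ is a quasi-tree.
\end{proposition}
\begin{proof}
Use $x$ as base point and put $Z=Z_x(\W)$. We use the following observation repeatedly.

\smallskip
$(*)$ \emph{If the part of a geodesic $[x,u]$ between depths $t$ and $t'$ does not avoid $\W$, then there is $q\in Z$ with $t\le|q|\le t'+2\delta$ whose shadow contains $u$ and all its neighbours.}
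\smallskip

Indeed, orient the offending marker along $[x,u]$ and let $q$ be its front.

Suppose first that no $q\in Z$ with $|q|\ge|v|$ has $y$ in its shadow. By $(*)$ we have $d_Y(v,y)\le1$, and we are done. Otherwise choose such a $q$ of least depth $s$. It lies within $\theta+\delta$ of $[x,y]$. By $(*)$, the part of $[v,y]$ of depth less than $s-2\delta$ avoids $\W$. Hence $d_Y(v,q)=O(\delta)$, and it suffices to show that every path passes close to $q$.

Let $U$ be the union of the shadows of the terms of all chains in $Z$ that start at $q$ and have all depths at least $s$. Then $y\in U$. By thinness and (H1), every $u\in U$ has $(q|u)_x\ge s-\Lambda'$, where $\Lambda'=\Lambda+\theta+\delta$. If $x\in U$ then $d(x,q)\le\Lambda'$, and we are done. So assume that $x\notin U$.

Given a path in $Y$ from $x$ to $y$, replace each edge by a geodesic of $X$ that avoids $\W$. Subpaths of such geodesics also avoid $\W$, so every vertex of the new path is within $Y$-distance $1$ of the old one. The new path has consecutive vertices $u'\notin U$ and $u\in U$. Let $u''$ be the point of $[x,u']$ of depth $\min\{s,|u'|\}$. Since $(q|u')_x\ge s-\Lambda'-1$, (H2) shows that $d(q,u'')\le 2\Lambda'+O(\delta)$.

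The segment $[u'',u']$ avoids $\W$. If it did not, $(*)$ would give a point of $Z$ of depth at least $s$ whose shadow contains both $u$ and $u'$, and then $u'$ would belong to $U$. So $d_Y(u',u'')\le1$. This proves the first assertion.

Now let $m$ be the midpoint of a $Y$-geodesic from $x$ to $y$. The path $[x,y]$ stays within $Y$-distance $\Delta$ of this geodesic. It therefore has consecutive vertices that are within $\Delta$ of the first half and of the second half respectively, and these are within $3\Delta+1$ of $m$. So every path in $Y$ from $x$ to $y$ passes within $4\Delta+1$ of $m$. A graph with this bottleneck property is a quasi-tree, by Manning's criterion \cite[Theorem 4.6]{Man}.
\end{proof}

\begin{proposition}\label{p:embed}
If $\W_1,\ldots,\W_m$ is a dense list of thin families, then the diagonal map $X\to Y(\W_1)\times\cdots\times Y(\W_m)$ is an equivariant quasi-isometric embedding that coarsely preserves medians.
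\end{proposition}
\begin{proof}
The map is equivariant and Lipschitz. Suppose that the list is $\ell$-dense. A geodesic $[x,y]$ contains $\lfloor d(x,y)/\ell\rfloor$ consecutive blocks of length $\ell$. For some $i$, a proportion at least $1/m$ of them have a marker of $\W_i$ lying on them. Call these blocks \emph{marked}, and identify each with its interval of depths.

Let $u',u$ be adjacent in $Y(\W_i)$, with $t'=(u'|y)_x\le t=(u|y)_x$. Suppose that $t>t'+\delta$. Then $(u'|u)_x\le t'+\delta$ by (H1). By (H2), each point of $[x,y]$ with depth in $(t'+\delta,t]$ is within $\delta$ of $[x,u]$, and within $2\delta$ of every geodesic from $u'$ to $u$. So $(t'+\delta,t]$ contains no marked block. In all cases, then, $[t',t]$ meets at most four marked blocks.

Along a path from $x$ to $y$ in $Y(\W_i)$, the function $u\mapsto(u|y)_x$ goes from $0$ to $d(x,y)$. The length of the path is therefore at least $\lfloor d(x,y)/\ell\rfloor/4m$.

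Finally, a median of $x,y,z$ in $X$ is close to all three sides of a geodesic triangle in $X$. By Proposition \ref{p:tree}, it is close to all three sides of a geodesic triangle in each $Y(\W_i)$, and so it is a coarse median there.
\end{proof}

\section{Stable cylinders}\label{s:Cyl}

Whether a geodesic passes near a given marker is a question with borderline cases, and a long geodesic may meet many of them. Thinness allows us to settle these cases coherently.

Let $\W$ be a thin family, with constant $\Lambda$, all of whose markers have length $L$. Let $w=(p,q)\in\W$, and call $q'\in Z_p(\W)$ \emph{distant} if $d(p,q')\ge L+\Lambda+\theta$. Define $U(w)$ to be the smallest set of vertices such that
\begin{itemize}
\item $y\in U(w)$ whenever $q$ lies on a geodesic from $p$ to $y$; and
\item if $q'$ is distant and $\Sh_p(q')$ meets $U(w)$, then $\Sh_p(q')\subseteq U(w)$.
\end{itemize}
Put
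\[
\Omega_\W(x,y)=\{w\in\W\mid y\in U(w)\text{ and }x\in U(\bar w)\}.
\]
This is equivariant, and exchanging $x$ and $y$ reverses all the markers. A marker of $\W$ that lies on a geodesic from $x$ to $y$, and points the same way, belongs to $\Omega_\W(x,y)$.

\begin{lemma}\label{l:narrow}
If $w\in\Omega_\W(x,y)$, then every geodesic from $x$ to $y$ passes within $5\delta$ of the back of $w$, and later within $5\delta$ of its front.
\end{lemma}
\begin{proof}
By symmetry and Lemma \ref{l:cross}(1), it is enough to show that $(q|y)_p\ge L-3\delta$ for all $y\in U(w)$. This is clear if $q$ lies on a geodesic from $p$ to $y$. Otherwise there are a point $y_0$ of that kind and a chain of distant points $q_1,\ldots,q_k$ with $y_0\in\Sh_p(q_1)$ and $y\in\Sh_p(q_k)$. Each of $(q|y_0)_p$, $(y_0|q_1)_p$, $(q_1|q_k)_p$ and $(q_k|y)_p$ is at least $L$, the third by thinness. Now apply (H1).
\end{proof}

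Say that a marker \emph{runs along} a geodesic $\sigma$ if its back and front lie within $10\delta$ of points of $\sigma$ that occur in this order.

\begin{lemma}\label{l:last}
Put $T=\Lambda+10\theta$. Suppose that some marker of $\W$ runs along $\sigma$, and let $e$ be the last point of $\sigma$ that corresponds to the front of such a marker. If $w=(p,q)\in\W$ runs along $\sigma$ and $d(q,e)>T$, then the set
\[
\{y\mid(\sigma^-|y)_{\sigma^+}\le\delta\}
\]
is either contained in $U(w)$ or disjoint from it.
\end{lemma}
\begin{proof}
Let $(p',q')$ be the marker that defines $e$, and let $p_0,p_0'$ be the points of $\sigma$ corresponding to $p,p'$. Both markers have length $L$ and $d(q,e)>T$, so $p_0,p_0',e$ occur in this order. Thus $(p|q')_{p'}\le30\delta$ and $d(p,q')\ge L+T-50\delta$. So $q'$ is a distant point of $Z_p(\W)$.

If $y$ is in the displayed set, then $(p_0|y)_e\le\delta$ by Lemma \ref{l:cross}(2), and so $(p|y)_{q'}\le21\delta$. Hence the whole set lies in $\Sh_p(q')$, which is either contained in $U(w)$ or disjoint from it.
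\end{proof}

\begin{proposition}\label{p:cyl}
If there is a dense list of $m$ thin families, then $X$ has a globally $m$-stable system of cylinders.
\end{proposition}
\begin{proof}
By Lemma \ref{l:pad} we may assume that the list $\W_1,\ldots,\W_m$ is $\ell$-dense and that all markers have length $L$. Let $C(x,y)$ be the $\ell$-neighbourhood of the set consisting of $x$, $y$ and the ends of the markers in $\bigcup_i\Omega_{\W_i}(x,y)$. By density and Lemma \ref{l:narrow}, this is a system of cylinders.

Given $x,y,z$, let $\sigma$ be the initial segment of $[x,y]$ of length $\lfloor(y|z)_x\rfloor$. By (H2) and (H3), both $(x,y)$ and $(x,z)$ follow $\sigma$. Let $e_i$ be the point that Lemma \ref{l:last} provides for $\W_i$, or $\sigma^+$ if no marker of $\W_i$ runs along $\sigma$.

Let $u\in B(x,(y|z)_x)$ belong to exactly one of $C(x,y)$ and $C(x,z)$. Then $u$ is within $\ell$ of $y$, of $z$, or of an end of a marker $w$ that belongs to exactly one of $\Omega_{\W_i}(x,y)$ and $\Omega_{\W_i}(x,z)$, for some $i$. In the first two cases $u$ is at bounded distance from $\sigma^+$. By Lemma \ref{l:narrow} the same is true in the third case, unless $w$ runs along $\sigma$. If it does, then $x\in U(\bar w)$, and exactly one of $y,z$ lies in $U(w)$. By Lemma \ref{l:last}, the front of $w$ is within $T$ of $e_i$.

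So $u$ is at uniformly bounded distance from one of $e_1,\ldots,e_m,\sigma^+$. By density, one of the $e_i$ is itself at uniformly bounded distance from $\sigma^+$. Hence $m$ balls suffice.
\end{proof}

Propositions \ref{p:orbit}, \ref{p:embed} and \ref{p:cyl} show that every hyperbolic group has property (QT) and globally stable cylinders. To reduce the number of families we will need a version of stability in which both endpoints move.

\begin{proposition}\label{p:two}
Let $\W_1,\ldots,\W_m$ be thin families whose markers all have length $L$. There is $T'$ such that every geodesic $\sigma$ has a subset $E$ of at most $2m+2$ points with the following property. If $v\in\sigma$ and $d(v,E)>s+T'$, then for each $i$ the set of markers in $\Omega_{\W_i}(x,y)$ with an end in $B(v,s)$ is the same for all pairs $(x,y)$ that follow $\sigma$.
\end{proposition}
\begin{proof}
Let $E$ consist of $\sigma^-$, $\sigma^+$ and the points that Lemma \ref{l:last} provides for each family, both for $\sigma$ and for its reverse. Take $T'$ much larger than $L$ and than the constants $T$ of the families.

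Suppose that $(x,y)$ and $(x',y')$ follow $\sigma$, and that $w\in\Omega_{\W_i}(x,y)$ has an end in $B(v,s)$. By Lemma \ref{l:cross}(1) and (H4), $[x,y]$ has a subsegment at Hausdorff distance at most $5\delta$ from $\sigma$. Since $v$ is far from $\sigma^\pm$, Lemma \ref{l:narrow} shows that $w$ runs along $\sigma$. Both ends of $w$ are at distance more than $T$ from $E$. So Lemma \ref{l:last} gives $y'\in U(w)$ and, applied to the reverse of $\sigma$, gives $x'\in U(\bar w)$.
\end{proof}

\section{The number of families}\label{s:Count}

Let $n=\dim\partial\Gamma$. This section is devoted to the following theorem.

\begin{theorem}\label{t:count}
There is a dense list of $n+1$ thin families.
\end{theorem}

We use the stability just proved to select widely spaced \emph{centres} along each geodesic. Some of these centres survive all small changes to the geodesic. We then colour the geodesics through such a centre with $n+1$ colours, according to where they meet a large sphere around it. Centres cannot be spaced widely along the axis of an element of small translation length, so these axes are treated separately.

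\subsection{Colouring spheres}

Recall that a metric space has \emph{asymptotic dimension} at most $n$ if, for every $A$, it is a union of $n+1$ subsets whose $A$-components are uniformly bounded. We quote two results.

\begin{theorem}[Buyalo--Lebedeva \cite{BL}]\label{t:BL}
Give $\partial\Gamma$ a visual metric. There is $\nu>0$ such that, for all sufficiently small $s$, the space $\partial\Gamma$ is a union of $n+1$ subsets whose $\nu s$-components have diameter at most $s$. Moreover $\asdim\Gamma=n+1$.
\end{theorem}

\begin{theorem}[Kasprowski \cite{Kas}]\label{t:Kas}
If a finite group $F$ acts by isometries on a proper metric space $M$, then $\asdim(F\backslash M)=\asdim M$.
\end{theorem}

For a non-empty finite set $c\subseteq\Gamma$, write $S(c,\rho)=\{u\mid d(u,c)=\rho\}$.

\begin{lemma}\label{l:spheres}
Fix $c$, and let $F$ be its stabilizer in $\Gamma$. For every $A$ there is $D'$ such that every sphere $S(c,\rho)$ is a union of $n+1$ $F$-invariant subsets whose $A$-components have diameter at most $D'$.
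\end{lemma}
\begin{proof}
We first ignore $F$. Using (H5), choose for each $u\in S(1,\rho)$ a point $\xi(u)\in\partial\Gamma$ such that a ray from $1$ to $\xi(u)$ passes within $\delta$ of $u$. Then
\[
d(u,u')=2\max\{0,\rho-(\xi(u)|\xi(u'))_1\}+O(\delta).
\]
Pull back a cover from Theorem \ref{t:BL}, with $\nu s$ a suitable constant multiple of the visual scale that corresponds to Gromov product $\rho-A/2$. This covers $S(1,\rho)$ by $n+1$ sets whose $A$-components are bounded independently of $\rho$. (If this $s$ is not small enough for Theorem \ref{t:BL}, then $\rho$ is bounded in terms of $A$.) The sphere $S(c,\rho)$ lies in a neighbourhood of $S(1,\rho)$ whose radius depends only on $c$, so the same holds for it. Consequently, if $\rho_{k+1}-\rho_k\to\infty$, then $M=\bigcup_kS(c,\rho_k)$ has asymptotic dimension at most $n$.

Suppose that the lemma fails for some $A$. Then there are radii $\rho_k$ for which it fails with $D'=k$. Spheres are finite, so we may assume that $\rho_{k+1}-\rho_k\to\infty$. The group $F$ is finite and acts on $M$. By Theorem \ref{t:Kas}, $F\backslash M$ is a union of $n+1$ sets whose $A$-components have diameter at most some $D_0$. Their preimages are $F$-invariant. Each $A$-component of a preimage is covered by $|F|$ balls of radius $D_0$, so it has diameter at most $|F|(2D_0+A)$. This is a contradiction for large $k$.
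\end{proof}

A marker has two ends, and its colour has to be useful whichever end is held fixed.

\begin{lemma}\label{l:colour}
For every $\beta$ there is $D$ with the following property. To each non-empty set $c$ of diameter at most $\beta$ and each $\rho$ one can assign, $\Gamma$-equivariantly, a symmetric function
\[
\chi_{c,\rho}\colon S(c,\rho)\times S(c,\rho)\to\{0,\ldots,n\}
\]
so that, for every $p\in S(c,\rho)$ and every $i$, the $3\beta$-components of
\[
\{q\mid\chi_{c,\rho}(p',q)=i\text{ for some }p'\in S(c,\rho)\text{ with }d(p,p')\le\beta\}
\]
have diameter at most $D$.
\end{lemma}
\begin{proof}
There are finitely many sets $c$ up to translation. So it is enough to fix $c$ and to find functions that are invariant under its stabilizer $F$.

Give $\R^n$ the supremum norm. Since $\asdim\R^n\le n$, there are $\nu'>0$ and a partition $\R^n=P_0\sqcup\cdots\sqcup P_n$ such that the $\nu'$-components of each $P_i$ have diameter at most $1/2$. Choose $A>\max\{15\beta/\nu',12\beta\}$, and write $S(c,\rho)=V_0\cup\cdots\cup V_n$ as in Lemma \ref{l:spheres}. Define $f\colon S(c,\rho)\to\R^n$ by
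\[
f_j(u)=\max\{0,\,1-3d(u,V_j)/A\},\qquad j=1,\ldots,n.
\]
This map is $F$-invariant and $(3/A)$-Lipschitz. Put $\chi_{c,\rho}(p,q)=i$ if $f(p)+f(q)\in P_i$.

Let $q_0,\ldots,q_k$ be a sequence in the displayed set with steps of size at most $3\beta$, and let $p_l'$ be a point that witnesses the membership of $q_l$. The points $f(p_l')+f(q_l)$ lie in $P_i$, and consecutive ones differ by at most $15\beta/A<\nu'$. They therefore form a set of diameter at most $1/2$, and the $f(q_l)$ form a set of diameter at most $1/2+6\beta/A<1$.

If every $q_l$ lies in $V_0$, the sequence has diameter at most $D'$. Otherwise some $q_l$ lies in $V_j$ with $j\ge1$. Then $f_j$ is positive on the whole sequence, which therefore stays within $A/3$ of $V_j$, and indeed within $A/3$ of a single $A$-component of $V_j$. So we may take $D=D'+A$.
\end{proof}

\subsection{Periodic markers}

An \emph{axis} of an element of infinite order is a bi-infinite geodesic joining its two fixed points in $\partial\Gamma$. For markers $w=(p,q)$ and $w'=(p',q')$, put $d(w,w')=\max\{d(p,p'),d(q,q')\}$.

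\begin{lemma}\label{l:axis}
There is $\alpha=O(\delta)$, with $\alpha\geq4\delta$, such that the following holds whenever $\tau$ is at least a sufficiently large multiple of $\delta$. Suppose that markers $w$ and $gw$, of length $L>60\tau$, both run along a geodesic $\gamma$, and that $\tau\le d(w,gw)\le10\tau$. Then $g$ has infinite order, and a subsegment of $\gamma$ of length $L-60\tau$ lies within $\alpha$ of an axis of $g$. Moreover, $g$ moves some point of this axis by at most $11\tau$.
\end{lemma}
\begin{proof}
Let $s$ be the signed displacement along $\gamma$ from $w$ to $gw$, so that $|s|=d(w,gw)+O(\delta)$. Let $v=\gamma(t)$ lie between the ends of $w$, at distance at least $20\tau$ from both. By (H4), $g^{\pm1}v$ is within $O(\delta)$ of $\gamma(t\pm s)$. Hence $(g^{-1}v|gv)_v=O(\delta)$, while $d(v,gv)=|s|+O(\delta)$ is much larger. The standard estimate for broken geodesics with long sides shows that the orbit $(g^jv)_{j\in\mathbb Z}$ is a quasi-geodesic, and that it lies within $O(\delta)$ of every axis of $g$.
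\end{proof}

We now fix constants, in the following order.
\begin{itemize}
\item $\beta\ge10\theta$ is a multiple of $\delta$ that exceeds $\alpha$ and the finitely many bounds $O(\delta)$ in the rest of this section. None of these bounds depends on $\beta$ or on the later choices.
\item $N$ bounds the number of points of a given depth that lie within $\alpha+2\delta$ of a bi-infinite geodesic.
\item $D$ is given by Lemma \ref{l:colour}.
\item $R\ge100\beta$ is given by Lemma \ref{l:local}, and $\tau=100R$ is large enough for Lemma \ref{l:axis}.
\end{itemize}

Call an axis \emph{short} if it is an axis of an element that moves one of its points by at most $11\tau$. Only finitely many pairs of boundary points are joined by a short axis that meets $B(1,2\delta)$. Two axes that share one endpoint share both. So there is $\ell_1$ with the following property: if a geodesic of length $\ell_1$ lies within $2\delta$ of each of two short axes, then these axes have the same endpoints.

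Put $\ell_0=\ell_1+100R$. A marker is \emph{periodic} if it has length $\ell_0$ and both of its ends lie within $\alpha$ of one short axis.

\begin{lemma}\label{l:run}
Let $(p',q')$ be a periodic marker with short axis $\lambda$, and let $\gamma$ be a geodesic with $\gamma(0)=x$. If $(x|q')_{p'}\le2\theta$ and $d(\gamma(t),q')\le R$, then $\gamma([t-\ell_0+2R,\,t-2R])$ lies within $2\delta$ of $\lambda$.
\end{lemma}
\begin{proof}
By (H3) and (H2), $p'$ is within $O(\delta)$ of a point $\gamma(t')$ with $|t'-(t-\ell_0)|\le R+O(\delta)$. So $\lambda$ passes within $O(\delta)$ of $\gamma(t')$ and within $R+\alpha$ of $\gamma(t)$. Apply (H4).
\end{proof}

\subsection{Centres}

Choose $L\ge\ell_0+60\tau$ large enough for Proposition \ref{p:orbit}. Let $\mathcal V_1,\ldots,\mathcal V_m$ be the thin families $\Gamma w\cup\Gamma\bar w$ with $w$ of length $L$, and write $\Omega_j=\Omega_{\mathcal V_j}$.

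A \emph{cluster} of $\Omega_j(x,y)$ is a $2\tau$-component of this set of markers. It is \emph{small} if its diameter is at most $20\tau$. The \emph{centre} of a cluster is the set of vertices that minimize the maximal distance to the ends of its markers. By Lemma \ref{l:narrow}, these ends lie within $5\delta$ of any geodesic from $x$ to $y$. So the centre lies within $O(\delta)$ of the midpoint of the subsegment that they span. Different clusters of $\Omega_j(x,y)$ occur one after the other along the geodesic, with gaps of at least $2\tau-O(\delta)$ between the backs of their markers. Their centres are therefore more than $\tau$ apart.

Define a collection $\Cen(x,y)$ of centres in $m$ stages. At stage $j$, add the centres of those small clusters of $\Omega_j(x,y)$ whose centres are at distance at least $\tau$ from every centre added at an earlier stage. The following properties are immediate.
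\begin{enumerate}[(C1)]
\item $\Cen(x,y)=\Cen(y,x)$ and $\Cen(gx,gy)=g\Cen(x,y)$.
\item Each member of $\Cen(x,y)$ has diameter at most $\beta$, and lies within $O(\delta)$ of every geodesic from $x$ to $y$. Distinct members are at least $\tau$ apart.
\item The centre of each small cluster is within $\tau$ of a member of $\Cen(x,y)$.
\item There is $L_1$ such that whether $c\in\Cen(x,y)$ depends only on those markers of the sets $\Omega_j(x,y)$ that have an end within $L_1$ of $c$.
\end{enumerate}
Say that $c$ is \emph{stable for} a geodesic $\sigma$ if $c\in\Cen(x,y)$ for every pair $(x,y)$ that follows $\sigma$. This does not depend on the orientation of $\sigma$, and it implies that $c$ lies within $O(\delta)$ of $\sigma$.

\begin{lemma}\label{l:stable}
There is $\rho\ge100L$ such that every geodesic $\sigma$ of length $\rho$ on which no periodic marker lies has a stable centre.
\end{lemma}
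\begin{proof}
First, every cluster of $\Omega_j(\sigma^-,\sigma^+)$ is small. A cluster that is not small contains three markers whose pairwise distances lie between $\tau$ and $10\tau$. Two of the three are in the same $\Gamma$-orbit, and Lemma \ref{l:axis} then gives a periodic marker on $\sigma$.

Every point of $\sigma$ is an end of a marker of length $L$ lying on $\sigma$. So, by (C3), every point of $\sigma$ is within $L_2=L+30\tau$ of a member of $\Cen(\sigma^-,\sigma^+)$.

Let $E$ and $T'$ be as in Proposition \ref{p:two}. Since $|E|\le2m+2$, for large $\rho$ there is $v\in\sigma$ with $d(v,E)>L_1+L_2+\beta+T'$. Take $c\in\Cen(\sigma^-,\sigma^+)$ within $L_2$ of $v$. By Proposition \ref{p:two} and (C4), $c$ is stable for $\sigma$.
\end{proof}

\subsection{The families}

Put $\rho_j=10\rho+10Rj$ for $j=0,1,2$. A marker $(p,q)$ is a \emph{candidate of colour $i$} if there are $c$ and $j$ such that
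\begin{itemize}
\item $c$ is stable for a subsegment $\sigma$, of length $\rho$, of a geodesic from $p$ to $q$;
\item $d(p,c)=d(q,c)=\rho_j$; and
\item $\chi_{c,\rho_j}(p,q)=i$.
\end{itemize}
Note that $\sigma$ is then at distance at least $8\rho$ from $p$ and from $q$. A candidate $(p,q)$ is \emph{obstructed} if there is a periodic marker $(p',q')$ with $d(q,q')\le R$ and $(p|q')_{p'}\le2\theta$. It is \emph{regular} if neither it nor its reverse is obstructed.

For $1\le i\le n$, let $\W_i$ be the set of regular candidates of colour $i$. Let $\W_0$ consist of the regular candidates of colour $0$ together with all periodic markers. These are families, by (C1) and the symmetry and equivariance of $\chi$. The next two lemmas prove Theorem \ref{t:count}.

\begin{lemma}
The list $\W_0,\ldots,\W_n$ is $30\rho$-dense.
\end{lemma}
\begin{proof}
Let $\gamma$ be a geodesic of length $30\rho$ on which no periodic marker lies. By Lemma \ref{l:stable}, some $c$ is stable for a central subsegment of $\gamma$ of length $\rho$. For $j=0,1,2$, choose points $p_j$ and $q_j$ of $\gamma$, before and after this subsegment, at distance $\rho_j$ from $c$. Each $(p_j,q_j)$ is a candidate of some colour.

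Suppose that two of these candidates are obstructed, and that their fronts are $\gamma(t)$ and $\gamma(t')$. Then we may assume that $9R\le t'-t\le21R$. By Lemma \ref{l:run}, each of the segments
\[
\gamma([t-\ell_0+2R,\,t-2R])\quad\text{and}\quad\gamma([t'-\ell_0+2R,\,t'-2R])
\]
lies within $2\delta$ of a short axis. They overlap in length at least $\ell_0-25R\geq\ell_1$, so the two axes have the same endpoints. The union of the segments has length at least $\ell_0+5R$, and lies within $4\delta\le\alpha$ of either axis. So a periodic marker lies on $\gamma$, a contradiction.

Thus at most one of the three candidates is obstructed. In the same way, at most one has obstructed reverse. Some candidate is therefore regular.
\end{proof}

\begin{lemma}
Each $\W_i$ is thin.
\end{lemma}
\begin{proof}
We apply Lemma \ref{l:local} to $Z=Z_x(\W_i)$. Let $(p,q)$ and $(p',q')$ be markers in $\W_i$ that are seen from $x$, with $d(q,q')\le R$.

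It is impossible for one to be a regular candidate and the other periodic. Indeed, suppose that $(p,q)$ is the candidate. Its length is much greater than $\ell_0+R$, so $(p'|q)_p$ is large, and (H1) gives $(x|p')_p\le\theta+\delta$. Then $(x|p)_{p'}=d(p,p')-(x|p')_p$ is large, and (H1) gives $(p|q')_{p'}\le\theta+\delta$. So $(p,q)$ is obstructed.

Suppose that both markers are periodic. By Lemma \ref{l:run}, their axes both lie within $2\delta$ of a subsegment of $[x,q]$ of length $\ell_0-4R$, and so they have the same endpoints. Hence $q'$ is within $\alpha+2\delta$ of the axis of $(p,q)$. By the choice of $N$, condition (i) of Lemma \ref{l:local} holds at $q$.

Suppose finally that both are candidates, with data $(c,\sigma,j)$ and $(c',\sigma',j')$. By Lemma \ref{l:cross}(2), the pair $(x,q)$ follows $\sigma$ and the pair $(x,q')$ follows $\sigma'$. The end of $\sigma'$ is at distance at least $8\rho$ from $q'$, and $d(q,q')\le R$, so (H1) shows that $(x,q)$ follows $\sigma'$ as well. By stability, $c$ and $c'$ both belong to $\Cen(x,q)$.

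Both centres lie within $O(\delta)$ of $[x,q]$, and their distances from $q$ differ by at most $21R$. Hence $d(c,c')\le21R+O(\delta)<\tau$, and $c=c'$ by (C2). Now
\[
|\rho_j-\rho_{j'}|=|d(q,c)-d(q',c)|\le R,
\]
so $j=j'$. Since $c$ is within $O(\delta)$ of both $[x,q]$ and $[x,q']$, both $q$ and $q'$ have depth $d(x,c)+\rho_j+O(\delta)$. Both $p$ and $p'$ lie within $O(\delta)$ of $[x,q]$, at depth $d(x,c)-\rho_j+O(\delta)$. Therefore the depths of $q$ and $q'$ differ by at most $\beta$, and $d(p,p')\le\beta$. As $\chi_{c,\rho_j}(p',q')=i$, we have shown that $Z\cap B(q,R)$ is contained in the set displayed in Lemma \ref{l:colour}. So condition (ii) of Lemma \ref{l:local} holds at $q$.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{t:A} and \ref{t:B}]
Theorem \ref{t:A} follows from Theorem \ref{t:count} and Proposition \ref{p:cyl}. The quasi-trees and the embedding in Theorem \ref{t:B} come from Theorem \ref{t:count} and Propositions \ref{p:tree} and \ref{p:embed}. A product of $n$ quasi-trees has asymptotic dimension at most $n$, whereas $\asdim\Gamma=n+1$ by Theorem \ref{t:BL}. This proves the last assertion.
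\end{proof}

\section{Equations}\label{s:Eq}

\subsection{Canonical representatives}

For completeness we recall how Rips and Sela \cite[Section 3]{RS} turn cylinders into paths.

\begin{proof}[Proof of Theorem \ref{t:C}]
We may assume that $\Gamma$ is infinite. Take globally $k$-stable cylinders of width $\kappa\geq1$ in the Cayley graph for $\mathcal A$. For $u,v\in C(x,y)$, write $u\prec v$ if $d(u,v)>10\kappa$ and $d(x,u)<d(x,v)$. Exchanging $x$ and $y$ reverses this relation. Put
\[
\eta(u)=\#\{v\mid v\prec u\}-\#\{v\mid u\prec v\}.
\]
The non-empty level sets of $\eta$, in increasing order, are the \emph{slices} of $C(x,y)$.

If $d(x,v)-d(x,u)>10\kappa$ then $\eta(v)>\eta(u)$. So slices have bounded diameter, consecutive slices are at bounded distance, and boundedly many slices meet any ball of a given radius. For nearby $u$ and $v$, the difference $\eta(u)-\eta(v)$ depends only on $x$ and on the part of the cylinder near $u$. Therefore the slices of $C(x,y)$ and of $C(x,z)$ coincide, in the same order, up to depth $(y|z)_x$, apart from those that lie boundedly close to the $k$ exceptional balls or to the median of $x,y,z$.

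As $\Gamma$ is torsion-free, it acts freely on its non-empty finite subsets. So we may choose, equivariantly, a point in each such subset, and a geodesic joining each unordered pair of points. Let $P(x,y)$ be the path that goes from $x$ to $y$ through the chosen points of the slices, along the chosen geodesics. These paths are equivariant, $P(y,x)$ is the reverse of $P(x,y)$, and the length of $P(x,y)$ is bounded by a linear function of $d(x,y)$.

By the previous paragraph but one, every triangle formed by three such paths is a tripod with at most $3k+1$ loops of uniformly bounded length inserted. Each loop is a product of boundedly many conjugates of relators. Let $\rep(g)$ be the label of $P(1,g)$, and consider the triangle with vertices $1$, $g$ and $gh$.
\end{proof}

A system of equations is \emph{triangular} if each equation has the form $abc=1$, where each of $a,b,c$ is a variable, the inverse of a variable, or a coefficient. Any system can be made triangular by adding variables.

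\begin{corollary}
Let $\Gamma$, $\rep$ and $K$ be as in Theorem \ref{t:C}, and let $\Sigma$ be a triangular system over $\Gamma$, finite or infinite. Form a system $\widetilde\Sigma$ over $F(\mathcal A)$ as follows. Replace each coefficient $g$ by $\rep(g)$, and replace each equation $abc=1$ by the condition that $abc$ is a product of at most $K$ conjugates of elements of $\mathcal R^{\pm1}$. Then the solutions to $\Sigma$ are exactly the images in $\Gamma$ of the solutions to $\widetilde\Sigma$.
\end{corollary}
\begin{proof}
Solutions to $\widetilde\Sigma$ clearly map to solutions to $\Sigma$. Conversely, applying $\rep$ to a solution to $\Sigma$ gives a solution to $\widetilde\Sigma$.
\end{proof}

Each condition in $\widetilde\Sigma$ is a finite disjunction of equations in at most $K$ new variables. Neither the lift nor the size of this disjunction depends on $\Sigma$.

\subsection{Questions}

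The number of factors in Theorem \ref{t:B} is optimal. We do not know whether the same is true of the number of balls in Theorem \ref{t:A}.

\begin{question}
If a hyperbolic group $\Gamma$ has globally $k$-stable cylinders, must $k$ be at least $\dim\partial\Gamma+1$?
\end{question}

Our arguments use the local finiteness of $X$. Curve graphs are not locally finite, but they do embed equivariantly in finite products of quasi-trees \cite{PSZ}.

\begin{question}
Does the curve graph of a surface of finite type admit an equivariant quasi-isometric embedding in a product of $d$ quasi-trees, where $d$ is its asymptotic dimension?
\end{question}

\end{document}
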